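\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{claim}{Claim}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\kk}{\Bbbk}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CS}{\mathcal{S}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Pure Fields, $n$-Dependence and Definable V-topologies}
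\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the geometric form of Lang's conjecture, we show that every structure in a finite relational language is, up to elementary equivalence, definable in a pure field of characteristic $0$ which is stable, NIP or $n$-dependent exactly when the structure is.

\noindent Under the same assumption it follows that there are strictly $n$-dependent pure fields for every $n\geq 2$, contrary to a conjecture of Chernikov and Hempel.

\noindent Finally, we obtain an unstable NIP field none of whose finite extensions admits a definable V-topology.
\end{abstract}

\maketitle

\section{Introduction}
Much of the model theory of fields is guided by the expectation that a pure field with a tame theory must be one of the fields we already know. The oldest form of this expectation is the stable fields conjecture, according to which an infinite stable field is separably closed. Shelah's conjecture extends it to NIP fields, where real closed and henselian fields are also allowed. Higher in the hierarchy, Chernikov and Hempel \cite{CH2} conjecture that every $n$-dependent pure field is already NIP.

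There is substantial evidence for these conjectures. The first holds for large fields \cite{JTWY}, for strongly stable fields \cite{JY2} and in positive characteristic \cite{CFTY}. The second holds in finite dp-rank \cite{Johnson}, and it would give a complete list of NIP fields \cite{AJ}. As for the third, a PAC field which is not separably closed is $n$-dependent for no $n$ \cite{Hempel}. The usual plan of attack on Shelah's conjecture is to find a definable V-topology on an unstable NIP field and then to prove that it is t-henselian. Halevi, Hasson and Jahnke \cite{HHJ} began the systematic study of such topologies, and proved that a t-henselian NIP field has at most one.

We show that in characteristic $0$ this expectation conflicts, at every level of the hierarchy, with Lang's conjecture on varieties of general type (Conjecture \ref{C:lang}). Our main result is an analogue for fields of Mekler's construction for groups \cite{Mekler,CH1}.

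\begin{theorem*}[Theorem \ref{T:main}]
Assume Lang's conjecture, and let $\CA$ be an infinite structure in a finite relational language. There is a field $K$ of characteristic $0$ such that, in the language of rings:
\begin{enumerate}
\item a structure elementarily equivalent to $\CA$ is definable in $K$;
\item $K$ is stable if and only if $\CA$ is;
\item for every $n\geq 1$, $K$ is $n$-dependent if and only if $\CA$ is.
\end{enumerate}
\end{theorem*}

In the same way, any expansion of an algebraically closed field of characteristic $0$ by finitely many predicates occurs as the induced structure on a definable subfield of a pure field (Theorem \ref{T:expansion}). Applying the main theorem to random hypergraphs gives the following.

\begin{theorem*}[Corollary \ref{C:strict}]
Assume Lang's conjecture. For every $n\geq 2$ there is a pure field which is $n$-dependent but not $(n-1)$-dependent.
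\end{theorem*}

The fields we construct are not separably closed, real closed or t-henselian. One might hope to save the first half of the plan described above, at least for unstable fields. This also fails.

\begin{theorem*}[Corollary \ref{C:noV}]
Assume Lang's conjecture. There is an unstable NIP pure field no finite extension of which admits a definable V-topology.
\end{theorem*}

Lang's conjecture is open in general (see \cite{Xie} for a survey of related problems), and we have not been able to remove it from these statements. In particular, none of the three conjectures is refuted outright here. The hypothesis enters only through Lemma \ref{L:test}.

The field $K$ is obtained from an algebraically closed field $k$ in two steps. We first code a predicate on $k$ by adjoining generic points of certain curves. We then adjoin generic points of all varieties that admit no dominant map to a variety of general type of positive dimension. Types in $K$ are determined by a closure operator, which adds to a set the points of general type over it. The key point, which is unconditional, is that the closure of a finite tuple over a closed field is countably generated (Proposition \ref{P:countable}). Lang's conjecture is used to carry the description of types over to saturated models.

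The closest earlier construction we know is that of the curve-excluding fields of Johnson and Ye \cite{JY1}, where only one curve is kept from acquiring new points. Coding by points of curves is taken from Miller, Poonen, Schoutens and Shlapentokh \cite{MPSS}. The use of fibred powers to extract uniformity from Lang's conjecture is due to Caporaso, Harris and Mazur \cite{CHM}, and we rely on Abramovich's general form of their correlation theorem \cite{Abr}.

\section{Preliminaries}

\subsection{Varieties of general type}
All fields have characteristic $0$. A variety is a geometrically integral quasi-projective scheme over a field. It is \emph{of general type} if its smooth projective models have big canonical bundle; a point counts as a variety of general type. A finite tuple $y$ is \emph{of general type over} a field $E$ if $E(y)$ is the function field of a variety of general type over the relative algebraic closure of $E$ in $E(y)$. In particular, algebraic tuples are of general type.

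\begin{fact}\label{F:gt}
\begin{enumerate}
\item A tuple of general type over $E$ is of general type over every field containing $E$.
\item If $y$ is of general type over $E$ and $z$ is of general type over $E(y)$, then $(y,z)$ is of general type over $E$.
\item In a family of finite type, the set of points whose fibre is a variety of general type is constructible.
\item There are only finitely many birational maps between two varieties of general type.
\item For every $p$ there is $m$ such that $|mK_Y|$ defines a birational map for every smooth projective $Y$ of general type and dimension $p$.
\end{enumerate}
\end{fact}

Item (1) says that the general member of a covering family of subvarieties of a variety of general type is of general type. For this and (4) see \cite{Ueno}. Item (2) is additivity of the Kodaira dimension over a base of general type \cite{Viehweg}, item (3) follows from the invariance of plurigenera \cite{Siu}, and (5) is proved in \cite{HM,Takayama}.

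\begin{fact}\cite[Theorem 0.1]{Abr}\label{F:abr}
Let $Z\to X$ be a dominant morphism of varieties over an algebraically closed field, whose generic fibre is a variety of general type of positive dimension. For all large $N$, the $N$-pointed birational moduli map $\mu:Z^N_X\dashrightarrow V$ is a dominant map onto a variety of general type.
\end{fact}

Here $Z^N_X$ is the component of the fibred power that dominates $X$. We use only the following property of $\mu$. On a dense open set, $\mu(x;z_1,\dots,z_N)=\mu(x';z_1',\dots,z_N')$ implies that some birational map $Z_x\dashrightarrow Z_{x'}$ takes each $z_i$ to $z_i'$. By Fact \ref{F:gt}(4), $\mu$ is therefore generically finite on the general fibre over $X$.

\subsection{Lang's conjecture}
By Lang's conjecture we mean the following statement. Part (a) is from \cite{Lang}, and part (b) is a weak form of the expected algebraic hyperbolicity, see \cite{Demailly}.

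\begin{conjecture}\label{C:lang}
Every complex projective variety $V$ of general type has a proper Zariski closed subset $\Sigma$ such that:
\begin{enumerate}[(a)]
\item every subvariety of $V$ not contained in $\Sigma$ is of general type;
\item for every $g$, the curves in $V$ of geometric genus at most $g$ that are not contained in $\Sigma$ have bounded degree.
\end{enumerate}
\end{conjecture}

If $V$ is defined over $\overline{\Q}$, we may replace $\Sigma$ by the intersection of its conjugates over $\overline{\Q}$. Then (a) and (b) hold over every algebraically closed field, since any given subvariety is defined over a field that embeds in $\mathbb{C}$.

\subsection{Model theory and $n$-dependence}
A formula $\varphi(x_0,\dots,x_n)$ is \emph{$n$-independent} if in some model there are infinite sets $B_1,\dots,B_n$ such that its instances, as $x_0$ varies, cut out every subset of $B_1\times\dots\times B_n$. A theory is \emph{$n$-dependent} if it has no such formula, so $1$-dependent means NIP. Let $G$ be the countable random ordered $(n+1)$-partite $(n+1)$-uniform hypergraph. Every countable ordered hypergraph of this kind embeds in $G$.

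\begin{fact}\cite{CPT}\label{F:cpt}
A formula $\varphi(x_0,\dots,x_n)$ is $n$-independent if and only if some model contains tuples $(a_g)_{g\in G}$ such that $\varphi(a_{g_0},\dots,a_{g_n})$ holds exactly when $(g_0,\dots,g_n)$ is an edge. The tuples can be chosen $G$-indiscernible, that is, so that the type of any subfamily depends only on the quantifier-free type of its indices.
\end{fact}

All ultraproducts are taken with respect to a fixed non-principal ultrafilter on $\omega$.

\section{Closed Extensions of Fields}
Nothing in this section depends on Conjecture \ref{C:lang}.

\begin{definition}
A subfield $E$ of $L$ is \emph{closed in $L$}, written $E\leq L$, if every tuple from $L$ which is of general type over $E$ lies in $E$. A variety $X$ over $E$ is \emph{free} if $E\leq E(X)$. For a subfield $A\subseteq L$, we let $\cl(A)$ be the set of coordinates of tuples from $L$ of general type over $A$.
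\end{definition}

Note that a closed extension is regular, and that affine space is free.

\begin{lemma}\label{L:basic}
\begin{enumerate}
\item If $E\leq L$ and $L\leq N$ then $E\leq N$.
\item $\cl(A)$ is the smallest closed subfield of $L$ containing $A$.
\item If $E\leq L$ and $E'$ is linearly disjoint from $L$ over $E$, then $E'\leq E'L$. In particular, a variety is free if and only if its base change to any given extension is free.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) and (2) follow from Fact \ref{F:gt}(1),(2). For (3) we may assume that $L=E(X)$. If $E'$ is not closed in $E'(X)$, then $X_{E'}$ has a dominant rational map to a variety of general type of positive dimension. By Fact \ref{F:gt}(3) we can specialize this map to one over $\overline E$. The corresponding subfield of $\overline E(X)$ has finitely many conjugates over $E$. Their compositum is of general type by Fact \ref{F:gt}(1),(2). Being Galois invariant, it descends to a subfield of $L$, contradicting $E\leq L$.
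\end{proof}

\begin{lemma}\label{L:curves}
Let $C_1,\dots,C_r$ be smooth projective curves over $E$. Suppose that a tuple $y$ from $E(C_1\times\dots\times C_r)$ is of general type and of transcendence degree $p$ over $E$. Then $y$ lies in $E(\prod_{j\in J}C_j)$ for some $J$ of size $p$.
\end{lemma}
\begin{proof}
Let $Y$ be a smooth projective model of $E(y)$. The bundle $\Omega^p$ on the product is the direct sum of the line bundles $\omega_J=\bigotimes_{j\in J}\omega_{C_j}$, $|J|=p$. Choose $J$ such that the pullback of a nonzero rational $p$-form on $Y$ has a nonzero $J$-component. Pulling back and projecting embeds $H^0(Y,mK_Y)$ in the space of sections of $\omega_J^{\otimes m}$, and preserves ratios of sections. By the K\"unneth formula all sections of $\omega_J^{\otimes m}$ come from $\prod_{j\in J}C_j$. For suitable $m$ the ratios generate $E(y)$.
\end{proof}

A variety $X$ over an ultraproduct $E=\prod E_i$ is given by varieties $X_i$ over $E_i$ of bounded complexity.

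\begin{lemma}\label{L:free}
If $X$ is free then so is $X_i$ for almost all $i$.
\end{lemma}
\begin{proof}
We may assume that $X$ is smooth and projective. Suppose that almost every $X_i$ dominates a variety $Y_i$ of general type of dimension $p>0$. Take $m$ as in Fact \ref{F:gt}(5), and embed $(\Omega_X^p)^{\otimes m}$ in a direct sum of copies of $\mathcal O(c)$. This embedding induces one on almost every $X_i$. Since $m$-canonical forms on $Y_i$ pull back to sections of $(\Omega_{X_i}^p)^{\otimes m}$, their ratios are functions of bounded degree on $X_i$. Some $p+1$ of these ratios generate $E_i(Y_i)$. They define a rational map on $X$, whose image is of general type by Fact \ref{F:gt}(3). This is a contradiction.
\end{proof}

We come to the main geometric result. Fact \ref{F:abr} concerns fibred powers of one family, whereas we need fibred products of different families. To reduce to the former, we make the parameters of the families part of the fibre.

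\begin{proposition}\label{P:countable}
Let $E\leq L$ and let $a$ be a finite or countable tuple from $L$. Then $\cl(E(a))$ is countably generated over $E$.
\end{proposition}
\begin{proof}
We may assume that $a$ is finite and, by Lemma \ref{L:basic}(3), that $E$ is algebraically closed. Suppose that the conclusion fails.

\begin{claim}
After enlarging $a$, there are uncountably many tuples $c_\alpha$ from $L$, of general type over $E(a)$, such that the fields $E(a,c_\alpha)$ are linearly disjoint proper extensions of $E(a)$. Either all these extensions are regular, or all are finite of the same degree $d$.
\end{claim}
\begin{proof}
For $\alpha<\omega_1$ choose $c_\alpha$ of general type over $E(a)$ and not contained in $L_\alpha=E(a,c_\beta:\beta<\alpha)$. The ideal of $c_\alpha$ over $L_\alpha$ is defined over $E(a,c_{\beta_1},\dots,c_{\beta_r})$ for finitely many $\beta_j<\alpha$. By Fodor's lemma the same $\beta_j$ work for uncountably many $\alpha$. Add the $c_{\beta_j}$ to $a$. If uncountably many of the resulting extensions are not regular, replace each of these by its algebraic part.
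\end{proof}

Let $X$ be a variety with function field $E(a)$. Passing to an uncountable subfamily, we may assume that the ideals of the $c_\alpha$ over $E(a)$ are obtained from one system of equations by substituting tuples $b_\alpha$ from $E$ for its coefficients. Let $B$ be an irreducible closed subset of affine space which is minimal among those containing $b_\alpha$ for uncountably many $\alpha$, and discard the other $\alpha$. Each proper closed subset of $B$ now contains $b_\alpha$ for only countably many $\alpha$. Hence the tuples $(b_{\alpha_1},\dots,b_{\alpha_N})$ with distinct indices are Zariski dense in $B^N$.

By constructibility the equations define a variety $Z$ dominating $X\times B$, with the following properties.
\begin{enumerate}[(i)]
\item The generic fibre of $Z\to X\times B$ is either a variety of general type of positive dimension, or finite of degree $d\geq 2$.
\item For every $N$, the generic fibre $W_N$ of $Z^N_X\to B^N$ is a free variety.
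\end{enumerate}
To see (ii), note that the fibre over $(b_{\alpha_1},\dots,b_{\alpha_N})$ has function field $E(a,c_{\alpha_1},\dots,c_{\alpha_N})\subseteq L$, so it is a free variety. A dominant map from $W_N$ to a variety of general type of positive dimension would spread out to a dense open set of fibres.

Properties (i) and (ii) survive when $B$ is replaced by a generically finite cover, so we may assume that $B$ is of general type. Since $W_2$ is geometrically integral, so is the generic fibre of $Z\to X$. This fibre is of general type by Fact \ref{F:gt}(2). It has positive dimension, for otherwise $W_2$ would be reducible. Thus Fact \ref{F:abr} applies to $Z\to X$.

Let $a,a'$ be independent generic points of $X$. By Fact \ref{F:gt}(4) there is a finite extension $\Omega$ of $E(a,a')$ over which all birational maps $Z_a\dashrightarrow Z_{a'}$ are defined. Fix a large $N$ and a point $b$ of $B^N$ generic over $E(a,a')$. Extend $a$ and $a'$ to generic points $(a,z)$ and $(a',z')$ of $W_N$ which are independent over $E(b)$.

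The tuple $\mu(a,z)$ is of general type over $E$, hence over $E(b)$. As $W_N$ is free, it lies in $E(b)$, and therefore $\mu(a,z)=\mu(a',z')$. So there is a birational map defined over $\Omega$ taking each $z_i$ to $z_i'$. Writing $\Lambda$ for the algebraic closure of $E(a,z)$, we get
\[
\Lambda(a',z')\subseteq\Lambda\Omega,\qquad\text{so}\qquad [\Lambda(a',z'):\Lambda(a')]\leq[\Omega:E(a,a')].
\]
But $\Lambda(a',z')$ is the function field of $W_N$ over $\Lambda$, so by (i) the degree on the left is infinite or equal to $d^N$. The degree on the right does not depend on $N$, which is a contradiction.
\end{proof}

\section{Uniformity from Lang's Conjecture}
From now on we assume Conjecture \ref{C:lang}.

\begin{definition}
A \emph{test family} is a morphism $\CY\to S$ of affine schemes of finite type over $\Q$, given with embeddings in affine spaces, such that:
\begin{enumerate}[(a)]
\item every subvariety of a geometric fibre is of general type;
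\item for every $g$, the curves of geometric genus at most $g$ in the geometric fibres have bounded degree.
\end{enumerate}
\end{definition}

By (a), any point of $\CY$ lying over a point of $S(E)$ is of general type over $E$. We prove a converse.

\begin{lemma}\label{L:test}
If $y$ is of general type over $E$, then there are a test family $\CY\to S$, a point $s\in S(E)$ and a point of $\CY_s(E(y))$ whose coordinates include $y$.
\end{lemma}
\begin{proof}
Choose $s$ in $E$ such that the ideal of $y$ over $E$ is defined over $\Q(s)$, and put $S=\Spec\Q[s]$ and $\CY=\Spec\Q[s,y]$. Since $(s,y)$ is the generic point of $\CY$, it suffices to find a dense open subset of $\CY$ satisfying (a) and (b). We may work over $\overline\Q$, one component at a time, and replace $S$ by a generically finite cover. So we may assume that the generic fibre is a variety of general type. If it is a point there is nothing to prove.

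Otherwise let $\mu:\CY^N_S\dashrightarrow V$ be as in Fact \ref{F:abr}, and let $\Sigma\subset V$ be given by Conjecture \ref{C:lang}. Choose a dense open $U\subseteq\CY^N_S$ on which $\mu$ is a morphism to $V\setminus\Sigma$ and is quasi-finite on the fibres over $S$. The coordinates on $\CY^N_S$ are algebraic over the function field of the image of $U$ in $V\times S$. After shrinking $U$, the degree of a curve that lies in a fibre over $S$ and meets $U$ is therefore at most a constant times the degree of its image in $V$.

Let $\CY^\circ$ be a dense open subset of the image of $U$ under the first projection. If $T$ is a subvariety of a geometric fibre of $\CY^\circ$, there are $y_2,\dots,y_N$ in the same fibre of $\CY$ such that $T\times\{(y_2,\dots,y_N)\}$ meets $U$. Thus $T$ is generically finite over a subvariety of $V$ not contained in $\Sigma$, and (a) and (b) follow from Conjecture \ref{C:lang}.
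\end{proof}

\begin{corollary}\label{C:elementary}
We have $E\leq L$ if and only if $\CY_s(L)=\CY_s(E)$ for all test families $\CY\to S$ and all $s\in S(E)$. In particular, the pairs $E\leq L$ form an elementary class.
\end{corollary}

\begin{lemma}\label{L:degree}
Let $X$ be a variety over $E=\prod E_i$. Then $E(X)\leq\prod E_i(X_i)$.
\end{lemma}
\begin{proof}
First suppose that $E(X)=E(t)$, and let $y=(y_i)$ be a tuple from $\prod E_i(t)$ of general type over $E(t)$. Adjoin $w$ with $w^2=t^6+1$. By Fact \ref{F:gt}(1),(2), the tuple $(t,w,y)$ is of general type over $E$, so it extends to a point of a test family over some $s=(s_i)\in S(E)$. For almost all $i$, the corresponding point over $E_i(t,w)$ parametrizes a curve of genus $2$ in the fibre over $s_i$. These curves have bounded degree, hence so do the rational functions $y_i$. Thus $y$ lies in $E(t)$.

For $t=(t_1,\dots,t_r)$ we use induction. Let $E'=\prod E_i(t_1,\dots,t_{r-1})$. Then $E(t)\leq E'(t_r)$ by the induction hypothesis and Lemma \ref{L:basic}(3), and $E'(t_r)\leq\prod E_i(t)$ by the first case. Finally, if $t$ is a transcendence basis of $E(X)$, then $\prod E_i(X_i)$ is the compositum of $\prod E_i(t)$ with the finite extension $E(X)$ of $E(t)$. Apply Lemma \ref{L:basic}(3) again.
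\end{proof}

\begin{lemma}\label{L:finite}
Let $E\leq L$, let $a$ be a finite tuple from $L$, let $\CY\to S$ be a test family and let $s(x,v)$ be a tuple of rational functions over $\Q$. There are a finite tuple $a^+$ from $\cl(E(a))$ and a tuple $\rho$ of rational functions over $\Q$ with the following property. For all $v$ in $E$, every $L$-point of $\CY$ over $s(a,v)$ equals $\rho(a^+,u)$ for some $u$ in $E$.
\end{lemma}
\begin{proof}
Let $(L^*,E^*)$ be an $\aleph_1$-saturated elementary extension of the pair $(L,E)$. Then $E^*\leq L^*$ by Corollary \ref{C:elementary}. By Proposition \ref{P:countable} and Lemma \ref{L:test}, $\cl(E^*(a))=E^*(a,c_1,c_2,\dots)$, where each $c_j$ is a point of a test family over $E^*(a)$. The points in the statement form a definable subset of this field. By saturation they are all rational functions of bounded degree in $a,c_1,\dots,c_r$, for some $r$, with coefficients $u$ in $E^*$. The existence of points $c_1,\dots,c_r$ of the same test families with this property is a first order statement about $a$, so it holds in $(L,E)$.
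\end{proof}

\section{Coding a Predicate in a Pure Field}\label{S:coding}
Fix a countable algebraically closed field $k$ and a set $D\subseteq k^e$.

\subsection{The construction}
Put $r=e+1$ and choose $q\geq r+5$ with $q+r$ even. Let $P\in\Q[x]$ have degree $q$ and distinct rational roots, chosen so that the only M\"obius transformation taking five roots of $P$ to roots of $P$ is the identity. Such $P$ exists because this is an open condition on the roots, and it holds for algebraically independent ones.

Let $U$ be the set of monic separable polynomials of degree $r$ that are coprime to $P$. For $d\in U$ let $C_d$ be the smooth projective curve with affine equation
\[
y^2=P(x)d(x).
\]
These curves all have the same genus $g\geq 2$. An isomorphism $C_d\to C_{d'}$ induces a M\"obius transformation preserving the branch points, and it takes at least $q-r$ roots of $P$ to roots of $P$. Hence $d=d'$, and the isomorphism is the identity or the hyperelliptic involution $\iota$.

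There is a $\emptyset$-definable injection of $k^e$ into $U(k)$. It sends $(d_1,\dots,d_e)$ to $x^r+d_1x^{r-1}+\dots+d_ex+c$, where $c\in\{0,\dots,q+r\}$ is least such that this polynomial is in $U$. We may therefore assume that $D\subseteq U(k)$.

Let $F=k(p_d:d\in D)$, where the $p_d$ are independent generic points of the curves $C_d$. By the usual bookkeeping there is a chain
\[
F=K_0\subseteq K_1\subseteq\cdots,\qquad K_{n+1}=K_n(X_n),\qquad K=\bigcup_nK_n,
\]
with $X_n$ free over $K_n$, such that every free variety over $K$ is the base change of $X_n$ for infinitely many $n$. By Lemma \ref{L:basic}(1), $K_n\leq K$ for all $n$. We regard $K$ as a pure field.

\begin{lemma}\label{L:definable}
The sets $k$, $D$ and $\mathcal P=\{p_d,\iota p_d:d\in D\}$ are $\emptyset$-definable in $K$.
\end{lemma}
\begin{proof}
Let $C$ be a curve over $k$ of genus at least $g$, and $p\in C(K)\setminus C(k)$. Since $F\leq K$, the point $p$ is $F$-rational. By Lemma \ref{L:curves} it lies in $k(p_d)$ for some $d\in D$, so it defines a non-constant map $C_d\to C$. By the Riemann--Hurwitz formula this map is an isomorphism.

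Consequently, if $x^m+y^m=1$ is a Fermat curve of genus greater than $g$, then $k=\{x\in K:\exists y\ x^m+y^m=1\}$. Moreover, $D$ is the set of $d\in U(k)$ such that $C_d(K)\neq C_d(k)$, and $\mathcal P$ is the set of the points witnessing this.
\end{proof}

\subsection{Types}
Let $\KK$ be the ultrapower of $K$, which is $\aleph_1$-saturated. Let $(\kk,\DD)$ be the ultrapower of $(k,D)$, and put $\FF=\kk(p_d:d\in\DD)$. The field $\FF$ is the union of the definable sets $\FF_n$, where $\FF_n$ consists of the values at $n$ or fewer points of $\mathcal P(\KK)$ of rational functions of degree at most $n$ over $\kk$. It is in general smaller than the ultrapower of $F$.

\begin{lemma}\label{L:F}
$\FF\leq\KK$.
\end{lemma}
\begin{proof}
Let $y=(y_i)$ be of general type over $\FF$. Then it is of general type over $\kk(p)$ for some finite tuple $p=(p_i)$ of points $p_d$, and we may assume that it is a point of a test family over $\kk(p)$. For almost all $i$, the tuple $y_i$ is then of general type over $k(p_i)$, so it lies in $F$. By Lemma \ref{L:curves}, it lies in $k(p_i,p_i')$, where $p_i'$ consists of at most $|y|$ further points $p_d$. Let $p'=(p_i')$. Lemma \ref{L:degree} gives $\kk(p,p')\leq\prod k(p_i,p_i')$, and so $y$ lies in $\kk(p,p')\subseteq\FF$.
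\end{proof}

For an algebraically closed $k_0\subseteq\kk$, write $F(k_0)$ for the field generated over $k_0$ by the $p_d$ with $d\in\DD\cap U(k_0)$. For a subfield $E\subseteq\KK$ write $k_E=E\cap\kk$.

\begin{definition}
A countable subfield $E\subseteq\KK$ is \emph{based} if $k_E$ is algebraically closed, $F(k_E)\subseteq E$, and $E$ is linearly disjoint from $\FF$ over $F(k_E)$. It is \emph{good} if in addition $E\FF\leq\KK$. An isomorphism $E\to E'$ of based fields is \emph{admissible} if it maps $k_E$ onto $k_{E'}$ by a partial elementary map of $(\kk,\DD)$.
\end{definition}

\begin{lemma}\label{L:constants}
Let $f:E\to E'$ be admissible, and let $k_E\subseteq k_1\subseteq\kk$ with $k_1$ countable and algebraically closed. Then $f$ extends to an admissible map on $EF(k_1)$.
\end{lemma}
\begin{proof}
By saturation, extend $f{\restriction}k_E$ to an elementary map $\sigma$ on $k_1$. For $d\in\DD\cap U(k_E)$, the point $f(p_d)$ is $p_{\sigma(d)}$ or $\iota p_{\sigma(d)}$. Send $p_d$ to $p_{\sigma(d)}$ for the remaining $d\in\DD\cap U(k_1)$. This defines an isomorphism $F(k_1)\to F(\sigma(k_1))$, and it combines with $f$ by linear disjointness.
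\end{proof}

Let $\CY\to S$ be a test family, $s(x,v)$ a tuple of rational functions over $\Q$, and $n\in\mathbb N$. A \emph{bounding formula} for $(\CY,s,n)$ is a formula $\theta(x,x^+)$ which says, for some fixed $\rho$ and $n'$:
\begin{quote}
for all $v$ in $\FF_n$, every point of $\CY$ over $s(x,v)$ equals $\rho(x,x^+,u)$ for some $u$ in $\FF_{n'}$.
\end{quote}
By Corollary \ref{C:elementary} and saturation, a countable field $E$ satisfies $E\FF\leq\KK$ if and only if, for every $(\CY,s,n)$ and every $a$ in $E$, some bounding formula $\theta(a,a^+)$ holds with $a^+$ in $E$.

\begin{lemma}\label{L:good}
Every countable subset of $\KK$ is contained in a good field. Every countable elementary substructure of $\KK$ is good.
\end{lemma}
\begin{proof}
Let $a$ be a countable tuple. By Lemma \ref{L:F} and Proposition \ref{P:countable}, $\cl(\FF(a))=\FF(\bar a)$ for some countable $\bar a$ extending $a$. The ideal of $\bar a$ over $\FF$ is defined over some countable $F(k_0)$, and then $F(k_0)(\bar a)$ is good.

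Let $M\prec\KK$ be countable. A linear dependence over $\FF_n$ between elements of $M$ is witnessed in $M$, so $M$ is based. By the first part, every tuple $a$ from $M$ satisfies suitable bounding formulas $\theta(a,a^+)$. By elementarity the tuples $a^+$ can be found in $M$.
\end{proof}

\begin{lemma}\label{L:rich}
Let $E$ be good and let $X$ be a free variety over $E$. There is $a\in X(\KK)$, generic over $E\FF$, such that $E\FF(a)\leq\KK$.
\end{lemma}
\begin{proof}
By Lemmas \ref{L:basic}(3) and \ref{L:free}, the varieties $X_i$ are free over $K$ for almost all $i$. Enumerate $E$ and choose representatives of its elements. Choose $n(i)$ such that $K_{n(i)}$ contains the $i$-th coordinates of the first $i$ elements of $E$, and $K_{n(i)+1}$ is generated over $K_{n(i)}$ by a generic point $a_i$ of $X_i$. Let $a=(a_i)$ and $N=\prod K_{n(i)}$, so that $E\FF\subseteq N$. Then
\[
E\FF(a)\leq N(a)\leq\prod K_{n(i)+1}\leq\KK,
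\]
by Lemma \ref{L:basic}(3), Lemma \ref{L:degree} and Corollary \ref{C:elementary}, respectively.
\end{proof}

\begin{proposition}\label{P:qe}
Every admissible isomorphism between good fields is a partial elementary map of $\KK$.
\end{proposition}
\begin{proof}
We show that these maps form a back-and-forth system. Let $f:E\to E'$ be one of them. By Lemma \ref{L:good} and symmetry, it suffices to extend $f$ to a given good field $E_1\supseteq E$ so that the image is good. By Lemma \ref{L:constants} we may assume that $k_{E_1}=k_E$. Then $E_1$ is linearly disjoint from $E\FF$ over $E$. Since $E\FF\leq\KK$, it follows that $E\leq E_1$.

Consider the following conditions on the images of the elements of $E_1$:
\begin{enumerate}[(i)]
\item they define an embedding extending $f$;
\item the image is linearly disjoint from $\FF$ over $F(k_{E'})$;
\item all bounding formulas that hold in $\KK$ of tuples from $E_1$ hold of their images.
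\end{enumerate}
These are expressed by countably many formulas over $E'$, and any realization gives the required extension. So it is enough to satisfy the conditions involving a given finite tuple $a$ from $E_1$.

The locus of $a$ over $E$ is a free variety $X$. Apply Lemma \ref{L:rich} to $E'$ and $f(X)$, obtaining $a'$. Then $f$ extends to an admissible map $E(a)\to E'(a')$, and (i) and (ii) hold.

For (iii), suppose that a bounding formula for $(\CY,s,n)$, with data $\rho$ and $n'$, holds of $a$. Let $v'$ be in $\FF_n$ and let $y'$ be a point of $\CY$ over $s(a',v')$. As $E'\FF(a')\leq\KK$, the point $y'$ lies in $E'\FF(a')$. Using Lemma \ref{L:constants} for the inverse map, enlarge the admissible map so that its image contains $y'$ and the constants and points witnessing that $v'$ is in $\FF_n$. The preimage $y$ of $y'$ lies over $s(a,v)$ with $v$ in $\FF_n$. Hence $y=\rho(a,u)$ for some $u$ in $\FF_{n'}$. Enlarge the map once more, to include the witnesses for $u$. Its value $u'$ at $u$ is in $\FF_{n'}$, and $y'=\rho(a',u')$.
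\end{proof}

\begin{corollary}\label{C:induced}
Every subset of $k^n$ that is definable in $K$ is definable in $(k,D)$.
\end{corollary}
\begin{proof}
The field $K\prec\KK$ is good. Suppose that two tuples from $\kk$ have the same type over $k$ in $(\kk,\DD)$. By the proof of Lemma \ref{L:constants}, the identity on $K$ extends to an admissible map of good fields taking one to the other. So they have the same type over $K$, and the result follows by compactness.
\end{proof}

\section{Stability and $n$-Dependence}
We first isolate a general transfer principle, which does not use Lang's conjecture. Countable models are treated as enumerated tuples.

\begin{definition}
Countable models $A_0,\dots,A_n$ containing a model $M$ are \emph{independent over $M$} if, after some reordering, $\tp(A_0\dots A_{j-1}/A_j)$ is finitely satisfiable in $M$ for each $j\geq 1$.

Let $T$ be a complete countable theory, and let $\CS$ be a structure which is $\emptyset$-definable in $T$. We say that $T$ is \emph{controlled by} $\CS$ if the following holds. Suppose that $(A_0,\dots,A_n)$ and $(A_0',\dots,A_n')$ are both independent over $M$, that $A_j\equiv_MA_j'$ for all $j$, and that the tuples $(\CS(A_j))_{j\leq n}$ and $(\CS(A_j'))_{j\leq n}$ have the same type in $\CS$. Then $(A_j)_{j\leq n}\equiv(A_j')_{j\leq n}$.
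\end{definition}

\begin{proposition}\label{P:transfer}
Suppose that $T$ is controlled by $\CS$. If $\CS$ is stable then so is $T$, and if $\CS$ is $n$-dependent then so is $T$.
\end{proposition}
\begin{proof}
We form indiscernibles and hulls in a Skolemization of $T$.

Suppose that $T$ is unstable. Take an indiscernible sequence $(a_i)_{i<\omega+\omega}$ ordered by a formula of $T$. Let $M$ be the Skolem hull of $(a_i)_{i<\omega}$, and for $i\geq\omega$ let $A_i$ be the hull of $Ma_i$, enumerated by terms. For $i<j$, the type $\tp(A_i/A_j)$ is finitely satisfiable in $M$. Hence $(A_i,A_j)$ and $(A_j,A_i)$ are both independent over $M$, and they have different types in $T$. So their $\CS$-parts have different types in $\CS$, and a formula distinguishing these types has the order property.

Now suppose that $\varphi(x_0,\dots,x_n)$ is $n$-independent in $T$. We build an ordered $(n+1)$-partite hypergraph in which each part consists of $\omega$ \emph{old} vertices followed by $\omega$ \emph{new} ones. Decide independently, with probability $1/2$, whether each tuple with an old vertex is an edge, subject to the rule that the decision depends only on its old vertices. On the new vertices put a copy of the edge relation of the random hypergraph.

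Almost surely the following holds. Let $(g_0,\dots,g_n)$ be new vertices, one from each part, let $1\leq j\leq n$, and let $I$ be a finite set of old vertices. Then there are old vertices $g_0',\dots,g_{j-1}'$ with the same quantifier-free type over $Ig_j$ as $g_0,\dots,g_{j-1}$. Indeed, this prescribes finitely many independent decisions, and there are infinitely many disjoint candidates above $I$.

By Fact \ref{F:cpt} there is an indiscernible family $(a_g)$ indexed by this hypergraph, on which $\varphi$ defines the edges. Let $M$ be the Skolem hull of the $a_g$ with $g$ old. For $g$ new, let $A_g$ be the hull of $Ma_g$. New vertices from the same part have the same quantifier-free type over the old ones, so the corresponding models $A_g$ have the same type over $M$. By the previous paragraph, each tuple $(A_{g_0},\dots,A_{g_n})$ is independent over $M$. Its type depends only on whether $(g_0,\dots,g_n)$ is an edge, and $\varphi$ distinguishes the two types. Since $T$ is controlled by $\CS$, some formula $\psi$ of $\CS$ distinguishes their $\CS$-parts. Then $\psi$ defines the random hypergraph on suitable finite subtuples of the $\CS(A_g)$, so it is $n$-independent.
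\end{proof}

We return to the field $K$ of Section \ref{S:coding}.

\begin{lemma}\label{L:compositum}
Let $M\prec A\prec\KK$ be countable, and let $B\supseteq M$ be a field with $B\FF\leq\KK$. Suppose that $\tp(B/A)$ is finitely satisfiable in $M$. Then $A\FF$ and $B\FF$ are linearly disjoint over $M\FF$, and $AB\FF\leq\KK$.
\end{lemma}
\begin{proof}
A linear dependence over $B\FF$ between elements of $A$ has coefficients that are polynomials in a tuple $b$ from $B$ and a tuple from some $\FF_n$. The existence of such a dependence is a formula in $b$ over $A$, so it holds for a tuple from $M$. This proves the linear disjointness.

Let $y\in\CY(\KK)$ be a point of a test family lying over $s(a,b,v)$, with $a$ in $A$, $b$ in $B$ and $v$ in $\FF_n$. We must show that $y$ lies in $AB\FF$. By Lemma \ref{L:good}, both $M\FF$ and $A\FF$ are closed in $\KK$. Apply Lemma \ref{L:finite} to $M\FF$ and $a$. The resulting tuple $a^+$ lies in $A\FF$. After changing $\rho$, we may assume that it lies in $A$, and we enlarge $a$ so that $a=a^+$. Let $X$ be the locus of $a$ over $M\FF$. It is a variety, and since $A$ is based it is defined over $MF(k_A)\subseteq A$.

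Consider the following property $\Psi(b')$ of a tuple $b'$:
\begin{quote}
for all $v'$ in $\FF_n$ and every point $y'$ of $\CY$ over $s(a,b',v')$, there is $u$ such that $y'=\rho(a,u)$ and, for generic $x\in X$, the point $\rho(x,u)$ is in $\CY$ and lies over $s(x,b',v')$.
\end{quote}
This is a formula over $A$. It holds for all $b'$ in $M$, because $u$ can then be taken in $M\FF$, over which $a$ is generic in $X$. By finite satisfiability $\Psi(b)$ holds. Take the corresponding $u$ for $y$ and $v$.

Let $x$ be a generic point of $X$ over $\KK$. By Lemma \ref{L:basic}(3), $B\FF(x)\leq\KK(x)$. Since $\rho(x,u)$ is a point of a test family over $B\FF(x)$, it lies in $B\FF(x)$. In other words, the rational map $\rho(\cdot,u)$ on $X$ is defined over $B\FF$. By linear disjointness $a$ is generic in $X$ over $B\FF$, so $y=\rho(a,u)$ lies in $B\FF(a)$.
\end{proof}

\begin{theorem}\label{T:expansion}
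Assume Conjecture \ref{C:lang}. Let $\mathcal K$ be an expansion of a countable algebraically closed field $k$ of characteristic $0$ by finitely many predicates. There is a pure field $K\supsetneq k$ in which $\mathcal K$ is definable, such that every subset of $k^n$ definable in $K$ is definable in $\mathcal K$. The field $K$ is stable, or $n$-dependent, if and only if $\mathcal K$ is.
\end{theorem}
\begin{proof}
Combine the predicates into a single set $D$, and let $K$ be as in Section \ref{S:coding}. In view of Lemma \ref{L:definable}, Corollary \ref{C:induced} and Proposition \ref{P:transfer}, it remains to show that the theory of $K$ is controlled by $(k,D)$.

Let $M$, $A_j$ and $A_j'$ be as in the definition, realized in $\KK$, and let $f_j:A_j\to A_j'$ be the maps given by the enumerations. Let $k_0$ be the algebraic closure of the compositum of the fields $k_{A_j}$, and put $E=A_0\cdots A_nF(k_0)$. Define $k_0'$ and $E'$ similarly.

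By Lemma \ref{L:compositum} and induction, $E\FF\leq\KK$ and the fields $A_j\FF$ are linearly disjoint over $M\FF$. Each $A_jF(k_0)$ is linearly disjoint from $M\FF$ over $MF(k_0)$, because $A_j$ is based. It follows that $E$ is the fraction field of the tensor product of the $A_jF(k_0)$ over $MF(k_0)$, and that $E$ is based with $k_E=k_0$. So $E$ is good, and likewise $E'$.

By assumption the restrictions of the $f_j$ to $\kk$ extend to one elementary map $k_0\to k_0'$. Distinct models $A_j$ meet only in $M$, so we can lift this map to an isomorphism $F(k_0)\to F(k_0')$ agreeing with each $f_j$ on $F(k_{A_j})$. Together with the $f_j$ it induces an admissible map $E\to E'$, which is elementary by Proposition \ref{P:qe}.
\end{proof}

To pass from expansions of fields to arbitrary structures we use an algebraically independent predicate, as in the $H$-structures of Berenstein and Vassiliev \cite{BV}.

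\begin{lemma}\label{L:H}
Let $\CA$ be a countably infinite structure in a finite relational language, with universe $H$. Regard the elements of $H$ as indeterminates, and let $k$ be the algebraic closure of $\Q(H,t_0,t_1,\dots)$. Let $\mathcal K$ be the expansion of $k$ by $H$ and the relations of $\CA$. Then the theory of $\mathcal K$ is controlled by $\CA$.
\end{lemma}
\begin{proof}
Work in an $\aleph_1$-saturated model. There $H$ is algebraically independent, and for every countable set $E$ there is an element transcendental over $\Q(E,H)$. Call a countable algebraically closed subfield $E$ \emph{$H$-independent} if it is algebraically independent from $H$ over $E\cap H$.

Let $f:E\to E'$ be an isomorphism of $H$-independent fields which maps $E\cap H$ onto $E'\cap H$ by a partial elementary map of $\CA$. We claim that $f$ is elementary. Given an element $b$, choose a finite tuple $h$ from $H\setminus E$ such that $b$ is either algebraic over $E(h)$ or transcendental over $E(H)$. By saturation, match $h$ with a tuple $h'$ having the corresponding type in $\CA$. These tuples are algebraically independent over $E$ and $E'$ respectively, so $f$ extends to the algebraic closure of $E(h)$. If $b$ is not in this field, send it to an element transcendental over $E'(H)$ and pass to algebraic closures again. This gives a back-and-forth system, proving the claim.

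Countable models are $H$-independent. If $A_0,\dots,A_n$ are independent over $M$, then they are linearly disjoint over $M$, and the fields $A_j(H)$ are linearly disjoint over $M(H)$, by the first paragraph of the proof of Lemma \ref{L:compositum}. Hence the algebraic closure of $A_0\cdots A_n$ is $H$-independent and meets $H$ in $\bigcup_j(A_j\cap H)$. The lemma now follows from the claim.
\end{proof}

\begin{theorem}\label{T:main}
Assume Conjecture \ref{C:lang}, and let $\CA$ be an infinite structure in a finite relational language. There is a pure field $K$ of characteristic $0$ in which a structure elementarily equivalent to $\CA$ is definable, and which is stable, or $n$-dependent, if and only if $\CA$ is.
\end{theorem}
\begin{proof}
We may assume that $\CA$ is countable. Apply Theorem \ref{T:expansion} to the structure $\mathcal K$ of Lemma \ref{L:H}, and use Proposition \ref{P:transfer}.
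\end{proof}

\begin{corollary}\label{C:strict}
Assume Conjecture \ref{C:lang}. For every $n\geq 2$ there is a pure field which is $n$-dependent but not $(n-1)$-dependent.
\end{corollary}
\begin{proof}
The random $n$-uniform hypergraph is $n$-dependent but not $(n-1)$-dependent \cite{CPT}. Apply Theorem \ref{T:main}.
\end{proof}

\section{Definable V-topologies}
A V-topology is a field topology induced by a non-trivial valuation or absolute value. It is definable if and only if it has a definable bounded neighbourhood of $0$, and the existence of a definable V-topology is an elementary property \cite[Section 3]{HHJ}.

\begin{proposition}\label{P:noV}
Let $K$ be one of the fields constructed in Section \ref{S:coding}.
\begin{enumerate}
\item No field elementarily equivalent to $K$ is separably closed, real closed or henselian.
\item No finite extension of $K$ admits a V-topology definable in $K$.
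\end{enumerate}
\end{proposition}
\begin{proof}
(1) In any such field, the set $k=\{x:\exists y\ x^m+y^m=1\}$ of Lemma \ref{L:definable} is an algebraically closed proper subfield. This excludes separably closed and real closed fields. In a field with a non-trivial henselian valuation this set would contain a ball around $0$, and a subfield containing a ball is the whole field.

(2) Let $L$ be an extension of degree $n$, identified with $K^n$ by means of a basis, and let $\mathbb L$ be its ultrapower. By Lemma \ref{L:rich} there is $z\in\KK^n$, algebraically independent over $K\FF$, with $K\FF(z)\leq\KK$. By Proposition \ref{P:qe}, all such tuples have the same type over $K$. The defining conditions are preserved by birational automorphisms of affine $n$-space over $K$. Hence $z$, $z^{-1}$ and $cz$ for $c\in L^\times$, computed in $\mathbb L$, all have the same type over $K$.

Suppose that $O\subseteq L$ is a definable bounded neighbourhood of $0$ for a V-topology. As $O$ is bounded, there is $c\in L^\times$ such that no nonzero element lies in $cO$ together with its inverse. So $z\notin O(\mathbb L)$. As $O$ is a neighbourhood of $0$, there is $c'\in L^\times$ such that every nonzero element or its inverse lies in $c'O$. So $z\in O(\mathbb L)$, a contradiction.
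\end{proof}

\begin{corollary}\label{C:noV}
Assume Conjecture \ref{C:lang}. There is an unstable NIP pure field no finite extension of which admits a definable V-topology.
\end{corollary}
\begin{proof}
Apply Theorem \ref{T:expansion} to a countable algebraically closed field with a predicate for a non-trivial valuation ring. This structure is unstable and NIP. Now use Proposition \ref{P:noV}.
\end{proof}

\begin{remark}
Our fields have characteristic $0$ and define a proper infinite subfield by an existential formula, so they are not large. The construction therefore does not decide whether a large NIP field must be t-henselian or separably closed.
\end{remark}

\end{document}
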